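\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Exponential-algebraic closedness for two equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zilber's exponential-algebraic closedness conjecture predicts when a system of exponential polynomial equations has a complex solution. We prove it for systems of two equations, with any number of variables and exponentials. In particular it holds for all varieties whose additive projection is a surface. The proof uses limits at infinity of Lelong currents, which can be read off from Newton polytopes.
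\end{abstract}

\maketitle

\section{Introduction}

Let $T=(\C^*)^n$ and let $V\subset\C^n_z\times T_w$ be an irreducible algebraic variety. An \emph{exponential point} of $V$ is a point of the form $(z,e^z)$. We denote by $X$ the Zariski closure of the projection of $V$ to $\C^n$. Exponential points are then common zeros on $X$ of exponential polynomials
\[
\sum_{m\in\Z^n}c_m(z)e^{m\cdot z}.
\]
The variety $V$ is \emph{free} if none of the functions $m\cdot z$ and $w^m$, $m\in\Z^n\setminus\{0\}$, is constant on $V$. It is \emph{rotund} if, for each subspace $M\subset\Q^n$, the functions $m\cdot z$ and $w^m$ with $m\in M\cap\Z^n$ generate a field of transcendence degree at least $\dim M$ on $V$.

Zilber's \emph{exponential-algebraic closedness conjecture} \cite{Z05} says that every free and rotund variety has an exponential point. By \cite{BK} it implies that the complex exponential field is quasiminimal. It remains a hypothesis in current work such as \cite{Bays}; see \cite{AG} for a survey. The case of one equation goes back to Henson and Rubel \cite{HR}. The conjecture was proved by Brownawell and Masser \cite{BM} when $X=\C^n$, see also \cite{DFT,AKM}, and by Mantova and Masser \cite{MM} when $X$ is a curve. Gallinaro \cite{Gal} proved it when $V$ is the product of a linear space and a subvariety of $T$.

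Let $\kappa$ be the codimension in $T$ of a general fibre of $V\to X$. This is the number of independent equations imposed on $X$, and rotundity gives $\kappa\leq\dim X$. Our main result is the following.

\begin{theorem}\label{main}
Let $V$ be free and rotund, with $\kappa\leq2$. Then $V$ has exponential points, and their $z$-coordinates are Zariski dense in $X$. In particular, Zilber's conjecture holds whenever $\dim X\leq2$.
\end{theorem}

Nothing is assumed about $n$, about the Newton polytopes, or about the behaviour of $X$ at infinity, and the fibres need not be complete intersections. Along the way we strengthen the theorem of Mantova and Masser.

\begin{theorem}\label{curve}
If $V$ is free and rotund and $\dim X=1$, then the exponential points are Zariski dense in $V$.
\end{theorem}

We do not settle the conjecture for $\kappa\geq3$. Example~\ref{dioph} shows that already the case $\kappa=3$ contains a problem of a Diophantine nature.

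Our limit currents resemble those of Johansson and Samuelsson Kalm \cite{JS}. They average the Lelong current of an exponential polynomial over a large set of translates, and they find a limit carried by the edges of the Newton polytope. A comparison of masses excludes any remainder, and the Monge--Amp\`ere product of the limit counts intersections. See also Kazarnovskii \cite{Kaz} for currents of this kind. We also take limits of Lelong currents, using dilations near a divisor at infinity of $X$ in place of translations.

The two equations may have the same rate of growth at this divisor. We then find a point where the limit objects meet transversally, and we average over imaginary translates to get an exact solution. This last step, equidistribution combined with openness, is due to Zilber \cite{Z02} and Gallinaro \cite{Gal} in the linear case. The rates may also differ, as for
\[
e^x+e^y=1,\qquad e^{x^2}+e^{y^2}=1.
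\]
We then show that the absence of solutions forces the product of two limit currents to vanish, and that this product is in fact positive.

The paper is organized as follows. Section~\ref{sec:lelong} contains the estimates for Lelong currents. Theorem~\ref{curve} is proved in Section~\ref{sec:curve}. In Section~\ref{sec:fan} we study how the real part of a complex cone meets a tropical fan. Section~\ref{sec:surface} treats surfaces and is the main part of the proof. In the last section we deduce Theorem~\ref{main}.

\section{Lelong currents at infinity}\label{sec:lelong}

In this section $X$ is an irreducible affine variety of dimension one or two and $K=\C(X)$. Here and later we remove proper subvarieties from $X$ whenever convenient.

We use two facts about functional transcendence. First, exponentials of algebraic functions of one variable with nonconstant pairwise differences are linearly independent over the algebraic functions. The second is Ax's theorem \cite{Ax}: if $z_j$ and $w_j\neq0$, $j=1,\ldots,n$, lie in a differential field of characteristic zero, $\partial w_j=w_j\partial z_j$, and the $z_j$ are $\Q$-linearly independent modulo constants, then $(z,w)$ has transcendence degree at least $n+1$ over the constants.

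Let $E$ be a prime divisor on a smooth projective model of $X$. Choose $\tau\in K$ vanishing to first order along $E$, and $s\in K$ regular and nonconstant on $E$. These are local coordinates near a general point of $E$, and we let $D_1,D_2$ be the corresponding derivations. A \emph{chart at $E$} is a small polydisc $\Delta$ in variables $x=(x_1,x_2)$, $x_1\neq0$, mapped into $X$ by
\[
\tau=x_1/R,\qquad s=x_2,
\]
where $R\to\infty$. We regard $\Delta$ as an open set in the normal bundle of $E$. If $f\in K^*$ has pole order $a\in\Z$ along $E$, then
\begin{equation}\label{lead}
f=R^a\big(f^\natural(x)+O(1/R)\big),\qquad f^\natural(x)\neq0,
\end{equation}
locally uniformly outside finitely many \emph{exceptional lines} $x_2=\mathrm{const}$. If $X$ is a curve, then $s$, $x_2$, $D_2$ and the exceptional lines are absent.

Given countably many nonconstant functions, we can arrange that none of them is killed by $D_1$ or $D_2$. It is enough to replace $(\tau,s)$ by $(\tau+c\tau^2s,\,s+c\tau)$ for a suitable $c\in\C$.

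\begin{lemma}\label{rouche}
For each $\nu$ there is $c>0$ with the following property. Let $\varphi=\sum b_k\lambda^k$ be bounded by $1$ in the unit disc, let $\max_{k<\nu}|b_k|\geq\eta$, and let $0<\rho\leq c\eta$. Then there are $\rho'\in[c\rho,\rho]$ and $k<\nu$ such that $|b_k|\geq\eta(c\rho)^\nu$ and $\varphi$ has exactly $k$ zeros in $|\lambda|<\rho'$.
\end{lemma}

\begin{proof}
The function $\log\rho'\mapsto\max_{k<\nu}\log(|b_k|\rho'^k)$ has fewer than $\nu$ corners. For small $c$ we can thus choose $\rho'\in[c\rho,\rho]$ with $\log\rho'$ at distance at least $\log5$ from all of them. The largest term is then at least $\eta\rho'^{\nu-1}$, and at least twice the sum of the other terms with $k<\nu$. The remaining terms add up to at most $2\rho'^\nu$. Now use Rouch\'e's theorem.
\end{proof}

\begin{lemma}\label{limit}
Let $S=\sum_{j=1}^\nu\alpha_je^{\beta_j}$, with $\alpha_j\in K^*$ and $\beta_j\in K$. Let $D=D_i$ satisfy $D(\beta_j-\beta_k)\neq0$ for $j\neq k$. Assume that the $\beta_j$ have pole order at most $a>0$ along $E$, and put $h=\max_j\re\lim R^{-a}\beta_j$. For each sufficiently large $C$ the following hold as $R\to\infty$, locally uniformly outside finitely many exceptional lines.
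\begin{itemize}
\item[(i)] $R^{-a}\log|S|\to h$ in $L^1_{\rm loc}$, and hence $R^{-a}[S=0]\to dd^ch$.
\item[(ii)] On a line parallel to the $x_i$-axis, $S$ has fewer than $\nu$ zeros in each disc of radius $R^{-C}$.
\item[(iii)] Let $\gamma_R\to\infty$ and fix $N$. If $|D^kS(x)|\leq e^{-\gamma_RR^a}$ for all $k<N$, then on such a line $S$ has at least $N$ zeros within distance $R^{-C}$ of $x$.
\end{itemize}
\end{lemma}

\begin{proof}
The derivation $D$ is tangent to a family of algebraic curves, and on a general one the terms of $S$ are linearly independent. Their Wronskian is therefore $\prod e^{\beta_j}$ times an element of $K^*$. By Cramer's rule and \eqref{lead},
\[
\max_{k<\nu}|D^kS(x)|\geq R^{-C_0}\max_j|e^{\beta_j(x)}|
\]
for some $C_0$, while $|S|\leq R^{C_0}\max_j|e^{\beta_j(x)}|$ within distance $R^{-C_0}$ of $x$. So Lemma~\ref{rouche} applies with $\eta$ a negative power of $R$, and (ii) and (iii) follow.

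The plurisubharmonic function $R^{-a}\log|S|$ is at most $h+o(1)$. By Cauchy's estimates it is at least $h-o(1)$ somewhere within distance $R^{-C_0}$ of any given point. Hartogs' lemma now gives (i).
\end{proof}

The current $dd^ch$ is the limit current referred to in the introduction. Since $h$ is Lipschitz, it puts no mass on complex curves.

\begin{corollary}\label{zeros}
Let $X$ be a curve, let $\nu\geq2$ and $\beta_1=0$, and assume that the differences $\beta_j-\beta_k$, $j\neq k$, are nonconstant. Let $E$ be a point where the maximal pole order $a$ of the $\beta_j$ is positive. Then in some chart at $E$ the sum $S$ has at least $cR^a$ distinct zeros, where $c>0$. In particular $S$ has infinitely many zeros.
\end{corollary}

\begin{proof}
Here $h=\max_j\re(c_jx^{-a})$ with $c_1=0$ and some $c_j\neq0$. This function is not harmonic on $\C^*$. Apply (i) and (ii).
\end{proof}

Given $z_1,\ldots,z_r\in K$, we view a Laurent polynomial $P\in K[w^{\pm1}]$, $w=(w_1,\ldots,w_r)$, as the function $P(x,e^{z(x)})$. Accordingly $Dw^m=(m\cdot Dz)w^m$. The next lemma is a local and approximate counterpart of the estimate for common zeros of Noguchi, Winkelmann and Yamanoi \cite{NWY}.

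\begin{lemma}\label{gcd}
Assume that the $z_j$ have pole order at most $a>0$ along $E$, and that $D_i(m\cdot z)\neq0$ for all $i$ and all $m\neq0$. Let $P,g\in K[w^{\pm1}]$ be coprime and let $\gamma_R\to\infty$. In a chart whose closure avoids the exceptional lines of $P$, the mass of $[P=0]$ on the set $\{|g|\leq e^{-\gamma_RR^a}\}$ is $o(R^a)$.
\end{lemma}

\begin{proof}
The mass is computed by counting zeros on lines parallel to the axes. Fix one axis and let $D$ be the corresponding derivation. The Laurent polynomials with exponents in $[-\ell,\ell]^r$ form a $K$-space of dimension at least $\ell^r$. Its image in $K[w^{\pm1}]/(P,g)$ has dimension $O(\ell^{r-2})$. Let $N=\lfloor c\ell^2\rfloor$ with $c>0$ small. The conditions
\[
D^kS\in(P,g),\qquad k<N,
\]
then form a homogeneous system of linear differential equations for the coefficients of $S$, with more unknowns than equations. Such a system has a nonzero solution in $K$, because $K[D]$ is an Ore domain and no nonzero operator kills all of $K$. Fix such an $S$.

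At a zero of $P$ where $|g|\leq e^{-\gamma_RR^a}$, all $D^kS$ with $k<N$ are bounded by $e^{-\gamma_RR^a+O(R^a)}$. By Lemma~\ref{limit}\,(iii) there are $N$ zeros of $S$ within distance $R^{-C}$. Apply Lemma~\ref{limit}\,(ii) to $P$, and pass to a maximal $2R^{-C}$-separated set of these zeros of $P$. We see that on each line their number is at most $\nu/N$ times the number of zeros of $S$, where $\nu$ is the number of terms of $P$.

By Lemma~\ref{limit}\,(i) the mass of $[S=0]$ is at most $(C'\ell+o(1))R^a$, with $C'$ independent of $\ell$. So the mass in question is $O(R^a/\ell)$ outside any neighbourhood of the lines that are exceptional for $S$ or for the identities above. A small such neighbourhood carries little of the mass of $R^{-a}[P=0]$, again by (i). Finally let $\ell\to\infty$.
\end{proof}

\section{Exponential points over a curve}\label{sec:curve}

From now on ``definable'' refers to the o-minimal structure $\R_{\rm an,exp}$, which has analytic cell decomposition \cite{DM}. We need two counting results.

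The first is the form of the Pila--Wilkie theorem in \cite[Corollary~7.2]{HP}. Let $Y\subset\R^n\times\R^l$ be definable and let $\epsilon>0$. Suppose that the points $(k,u)\in Y$ with $k\in\Z^n$ and $|k|\leq H$ have more than $c(Y,\epsilon)H^\epsilon$ distinct $u$-coordinates. Then $Y$ contains a definable path along which $k$ is semialgebraic and $u$ is nonconstant.

The second is from \cite{BP}. An irreducible plane curve of degree $\delta\geq2$ has $O_\delta(H^{2/3})$ integer points in a square of side $H$.

\begin{proposition}\label{dense}
Let $X$ be a curve and let $z_1,\ldots,z_n\in K$ be such that no $m\cdot z$, $m\neq0$, is constant. Let $P\in K[w^{\pm1}]$ be irreducible, and assume that no $w^m$, $m\neq0$, is constant on $\{P=0\}\subset X\times T$. Then the points $(x,e^{z(x)})$ on this hypersurface are Zariski dense in it.
\end{proposition}

\begin{proof}
Suppose that $g$ is prime to $P$ and vanishes at all these points. After a monomial change of coordinates, $P$ has constant term $1$ and depends only on $w'=(w_1,\ldots,w_r)$, and its exponents span $\Q^r$. Let $g_1$ be the product of all nonempty proper subsums of $P$. It is prime to $P$. By Corollary~\ref{zeros} and Lemma~\ref{gcd}, a suitable chart contains at least $cR^a$ distinct zeros of $P$ with $g_1\neq0$. Here $a$ is the pole order of $z'=(z_1,\ldots,z_r)$. At each of these zeros write
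\[
z(x)=u+2\pi ik,\qquad k\in\Z^n,\quad \im u\in[0,2\pi)^n.
\]
Then $|k|\leq R^{O(1)}$.

We claim that $u'=(u_1,\ldots,u_r)$ takes at least $c'R^{a/3}$ values. If $r=1$, then $w_1$ is nonconstant on the curve $\{P=0\}$, so each value occurs a bounded number of times. Let $r\geq2$. For fixed $u'$, the integer points $(k_1,k_2)$ have size $O(R^a)$ and lie on a translate of the curve $(z_1,z_2)(X)/2\pi i$. This curve is not a line with rational direction. So each value occurs $O(R^{2a/3})$ times, and the claim follows.

Consider the definable set of $(k,x,u)$ with $k\in\R^n$ and $\im u\in[0,2\pi)^n$ such that
\begin{equation}\label{block}
z(x)=u+2\pi ik,\qquad P(x,e^u)=g(x,e^u)=0,\qquad g_1(x,e^u)\neq0.
\end{equation}
Apply the first counting result to its projection to $(k,u')$, and lift the path by definable choice. On a subinterval the path is analytic. We get holomorphic germs $k(\lambda),x(\lambda),u(\lambda)$ satisfying \eqref{block}, with $k$ algebraic over $\C(\lambda)$ and $u'$ nonconstant.

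Suppose that $x$ is transcendental over $\C(\lambda)$. Then no $m\cdot u$, $m\neq0$, is constant, so $(u,e^u)$ has transcendence degree at least $n+1$ by Ax's theorem. But $u$ is algebraic over $\C(\lambda,x)$, and $e^u$ satisfies two coprime equations over this field. So the transcendence degree is at most $2+(n-2)$, a contradiction.

Hence $x$ and $u$ are algebraic over $\C(\lambda)$. Group the terms of $P$ according to the class of $m\cdot u$ modulo constants. There are at least two groups, since $u'$ is nonconstant. By the linear independence of exponentials, each group sums to zero. This contradicts $g_1\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{curve}]
If $\kappa=1$, this is Proposition~\ref{dense}. If $\kappa=0$, then $V=X\times T$, and we use the linear independence of exponentials.
\end{proof}

\section{Fans and complex cones}\label{sec:fan}

Let $\mathcal F$ be a rational polyhedral complex of pure codimension two in $\R^n$, balanced with respect to positive weights $\mu_\sigma$. For each maximal face $\sigma$ choose a basis $\xi_1,\xi_2$ of the lattice $\sigma^\perp$ of integer vectors normal to $\sigma$, and use it to co-orient $\sigma$. The balancing condition says that
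\begin{equation}\label{cycle}
\sum_\sigma\mu_\sigma[\sigma]\otimes(\xi_1\wedge\xi_2)
\end{equation}
is a cycle with coefficients in $\Lambda^2\Z^n$.

Let $X_0$ be a holomorphic line bundle over a compact connected Riemann surface $E$, and let $\zeta\colon X_0\to\C^n$ be holomorphic and linear on the fibres. We call $\sigma$ \emph{transverse} if the functions $\xi_1\cdot\zeta$ and $\xi_2\cdot\zeta$ are linearly independent over $\C$.

\begin{lemma}\label{cross}
Assume that $\mathcal F$ is a fan with at least one transverse cone. Then infinitely many fibres of $X_0$ contain a point $x\neq0$ such that $\re\zeta(x)$ lies in a closed transverse cone.
\end{lemma}

\begin{proof}
Suppose that only finitely many fibres do. Choose a general $v\in\R^n$ such that $\re\zeta-v$ is transversal to all cones of $\mathcal F$ and takes some value in the relative interior of a transverse cone $\sigma_0$. Let $\Sigma$ be the pullback of \eqref{cycle} under $\re\zeta-v$, and let $\Sigma_\sigma$ be its part over $\sigma$. If $\xi_1\cdot\zeta$ and $\xi_2\cdot\zeta$ are linearly dependent over $\R$, then $\Sigma_\sigma$ is empty. We disregard such cones.

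On $\Sigma_\sigma$ we have $\xi_j\cdot\zeta=v_j+iy_j$, where $v_j=\xi_j\cdot v$ and $y_j=\xi_j\cdot\im\zeta$. With $\varphi_\sigma=v_1y_2-v_2y_1$ we get
\begin{equation}\label{ratio}
f_\sigma:=\frac{(v_1\xi_1+v_2\xi_2)\cdot\zeta}{(v_1\xi_2-v_2\xi_1)\cdot\zeta}
=\frac{v_1y_1+v_2y_2}{\varphi_\sigma}-i\,\frac{v_1^2+v_2^2}{\varphi_\sigma}.
\end{equation}
Here $f_\sigma$ is a meromorphic function on $E$, and it is nonconstant exactly when $\sigma$ is transverse. Let $E^\circ$ be $E$ minus the zeros of the denominators $(v_1\xi_2-v_2\xi_1)\cdot\zeta$ and the finitely many points from the first sentence.

Over $E^\circ$ we have $\varphi_\sigma\neq0$ on $\Sigma_\sigma$. Hence $\Sigma_\sigma$ is a graph over its image in $E^\circ$, and its orientation is determined by the sign of $\varphi_\sigma$. Moreover $\Sigma_\sigma\to E^\circ$ is proper. For transverse $\sigma$ this holds because an unbounded sequence would have a limit direction $x\neq0$ with $\re\zeta(x)\in\sigma$. For the other cones it holds because $(\re\xi_1\cdot\zeta,\re\xi_2\cdot\zeta)$ is injective on each fibre over $E^\circ$.

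Regard $\varphi_\sigma$ as a function on the image of $\Sigma_\sigma$, and extend it and its derivatives by zero. By \eqref{ratio}, $1/\varphi_\sigma$ is harmonic, and $d^c\varphi_\sigma$ is a universal constant times $y_1dy_2-y_2dy_1$. Thus $\varphi_\sigma$ and $d^c\varphi_\sigma$ arise by pairing $\xi_1\wedge\xi_2$ with $v\wedge\im\zeta$ and $\im\zeta\wedge d\im\zeta$, which do not depend on $\sigma$. Since $\Sigma$ is a cycle, all boundary terms in Green's formula cancel. So $\Psi=\sum\mu_\sigma|\varphi_\sigma|$ satisfies
\[
\nabla\Psi=\sum\mu_\sigma\nabla|\varphi_\sigma|,\qquad
\nabla^2\Psi=2\sum\mu_\sigma\frac{|\nabla\varphi_\sigma|^2}{|\varphi_\sigma|}
\]
in the sense of distributions on $E^\circ$, where $\nabla^2$ is the Laplacian in a local coordinate. Both right-hand sides are locally bounded.

The Cauchy--Schwarz inequality gives $2|\nabla\Psi|^2\leq\Psi\nabla^2\Psi$. Hence $1/(1+\Psi)$ is superharmonic. A bounded superharmonic function on a compact Riemann surface minus finitely many points is constant. So $\nabla^2\Psi=0$, and $f_{\sigma_0}$ is constant on an open set. This is a contradiction.
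\end{proof}

We also need a consequence of Gallinaro's theorem \cite[Theorem~8.8]{Gal}, which says that a free and rotund product $L\times Y$, with $L\subset\C^n$ linear and $Y\subset T$, has an exponential point. We identify tangent spaces of $T$ with $\C^n$ by the logarithm.

\begin{lemma}\label{linear}
Let $L\subset\C^n$ be a linear subspace and let $Y\subset T$ be an algebraic set of pure dimension $n-\dim L$. Assume that $L+T_wY=\C^n$ at some smooth point $w$. Then there is such a point with $\log|w|\in\re L$.
\end{lemma}

\begin{proof}
Take a component of $Y$ containing such a point, and a nonzero regular function $g$ on it that vanishes at all its points not of this kind. Replace $Y$ by the graph of $g$ in $T\times\C^*$ and $L$ by $L\times\C$. It is then enough to prove that $\log|Y|$ meets $\re L$ when $Y$ is irreducible.

We use induction on $n$. The hypothesis implies that $L\times Y$ is rotund. If it is free, Gallinaro's theorem applies. Suppose that $m\cdot z$ vanishes on $L$, with $m$ primitive. Then $w^m$ is nonconstant on $Y$, and for all but finitely many $c$ the slice $Y\cap\{w^m=c\}$ has a smooth point transversal to $L$ within $\{w^m=c\}$. Take $|c|=1$ and apply the induction hypothesis. Suppose instead that $w^m$ is constant on $Y$. Then $m\cdot z$ does not vanish on $L$. After translating $Y$ by an element of $\exp L$ we have $w^m=1$ on $Y$, and we apply the induction hypothesis to $Y$ and $L\cap m^\perp$.
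\end{proof}

\section{Exponential points over a surface}\label{sec:surface}

Let $X$ be an irreducible affine surface and let $z\colon X\to\C^n$ be generically finite. Let $V\subset X\times T$ be an irreducible subvariety dominating $X$, on which no $m\cdot z$ or $w^m$, $m\neq0$, is constant. For a subspace $M\subset\Q^n$ put
\[
\kappa(M)=\dim M-\operatorname{tr.deg}_KK(w^m:m\in M\cap\Z^n),
\]
computed in the function field of $V$.

\begin{proposition}\label{surface}
Assume that $\kappa(\Q^n)=2$ and that $\kappa(M)\leq1$ for each proper subspace $M$. Then $(x,e^{z(x)})\in V$ for a Zariski dense set of $x\in X$.
\end{proposition}

Since we may shrink $X$, it is enough to find one such $x$. Choose a smooth projective model of $X$ on which $(1:z)$ is a morphism to $\mathbb P^n$, and let $H$ be the pullback of the hyperplane at infinity. Since $H^2>0$, some component $E$ of $H$ has $H\cdot E>0$. Let $a$ be its multiplicity in $H$, and let
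\[
M_0=\{m\in\Q^n:\ m\cdot z\text{ has pole order less than }a\text{ along }E\}.
\]
This is a proper subspace, so $\kappa(M_0)$ is $0$ or $1$.

\subsection{The case $\kappa(M_0)=0$}
Let $X_0$ be the total space of $\mathcal O(-H)|_E$. The leading terms of $z$ define a map $\zeta\colon X_0\to\C^n$ that is linear on the fibres. Charts at $E$ are local charts on $X_0$, and in them $R^{-a}z\to\zeta$. We have $m\cdot\zeta=0$ exactly when $m\in M_0$. The components of $\zeta$ are not all proportional, since $H\cdot E>0$.

\smallskip
\noindent\emph{Step 1: the bounded exponents.}
The $m$ for which $m\cdot z$ has no pole along $E$ form a subspace of $M_0$. Choose coordinates in which it corresponds to a group of variables $(z^\sharp,w^\sharp)$. Let $\mathbf k\subset\C$ be a countable algebraically closed field of definition for all data, and put $K_1=\mathbf k(X)(e^{z^\sharp})$. The components of $e^{z^\sharp}$ are algebraically independent over $K$, and so are those of $w^\sharp$ on $V$. Substituting $w^\sharp=e^{z^\sharp}$ in the equations of $V$ thus gives an irreducible variety $W$ of codimension two over $K_1$.

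We drop the variables $(z^\sharp,w^\sharp)$ from the notation. Now every $m\cdot z$, $m\neq0$, has a pole along $E$. The elements of $K_1$ are meromorphic near general points of $E$, so they have pole orders and satisfy \eqref{lead}. There are only countably many of them.

Let $\Theta\subset\R^n$ be the tropicalization of $W$ with respect to the pole order, and let $\mathcal F$ be its tropicalization with respect to the trivial valuation. Both are balanced and of pure codimension two. The support of $\mathcal F$ is the union of the recession cones of the faces of $\Theta$; see \cite[Theorems~3.3.5, 3.4.14 and 3.5.6]{MS}.

\smallskip
\noindent\emph{Step 2: $\mathcal F$ has a transverse cone.}
The field $K_2=K_1(w^m:m\in M_0\cap\Z^n)$ is purely transcendental over $K_1$, since $\kappa(M_0)=0$. Let $W'$ be a geometric component of the generic fibre of $W$ over $K_2$. For a maximal cone $\sigma'$ of its tropicalization, $\sigma'^\perp$ spans a plane in $\Q^n/M_0$.

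Call two nonzero classes $m,m'\in\Q^n/M_0$ equivalent if $m\cdot\zeta$ and $m'\cdot\zeta$ are proportional. Each equivalence class, together with $0$, is a proper subspace. Suppose that no $\sigma'$ is transverse, so that each of the planes lies in one class. The planes of adjacent cones have a line in common, and the tropicalization of $W'$ is connected through codimension one \cite[Theorem~3.3.5]{MS}. So all the planes lie in a single class $N/M_0$. The corresponding projection of $W'$ then has codimension two, that is, $\kappa(N)=2$. This contradicts the hypothesis.

Hence some $\sigma'$ is transverse. A general point of $\sigma'$ comes from a valuation of $K_1(W)$ that is trivial on $K_2$. Compose it with a valuation of its residue field that is trivial on $K_1$ and gives $\Q$-independent values to the monomials of a basis of $M_0$. The result has maximal rational rank, so it determines a maximal cone $\sigma$ of $\mathcal F$. The span of $\sigma^\perp$ maps isomorphically onto that of $\sigma'^\perp$. Thus $\sigma$ is transverse.

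\smallskip
\noindent\emph{Step 3: $\re z$ meets a transverse face.}
For each transverse face $\sigma$ of $\Theta$ consider the real surface
\[
N_\sigma=\{\re\xi_1\cdot\zeta=\re\xi_2\cdot\zeta=0\}\subset X_0.
\]
By Lemma~\ref{cross}, the points where $\re\zeta$ lies in a transverse cone of $\mathcal F$ include a semialgebraic surface lying over an arc in $E$. Choose a general point $x_0$ of this surface. We may assume the following.
\begin{itemize}
\item The point $x_0$ lies on no exceptional line of any element of $K_1$.
\item For each transverse face, $(\xi_1\cdot\zeta,\xi_2\cdot\zeta)$ is a local biholomorphism at $x_0$.
\item Those $N_\sigma$ that pass through $x_0$ coincide near $x_0$ with one smooth surface $N$.
\end{itemize}
Let $B$ be a small closed real $2$-disc centred at $x_0$ and tangent to $iT_{x_0}N$. It meets $\bigcup N_\sigma$ only at $x_0$.

In the cycle \eqref{cycle} for $\Theta$, replace $\xi_1\wedge\xi_2$ by the value of $d(\xi_1\cdot\zeta)\wedge d(\xi_2\cdot\zeta)$ on a fixed basis of $T_{x_0}B$. This is a linear operation on the coefficients, so we get a cycle $\Theta'$ with complex coefficients. It is supported on the transverse faces. If $x_0\in N_\sigma$, then the $d(\xi_j\cdot\zeta)$ are real on $T_{x_0}B$. The new coefficient of $\sigma$ is then $\mu_\sigma$ times the Jacobian at $x_0$ of $(\re\xi_1\cdot\zeta,\re\xi_2\cdot\zeta)|_B$.

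For all small $\epsilon>0$ and all maps $B\to\R^n$ close to $\re\zeta$, the image of $\partial B$ avoids $\epsilon\Theta'$. So these maps all have the same intersection number with $\epsilon\Theta'$. We compute it for $\re\zeta+v$, where $v$ is small and general. Only faces with $x_0\in N_\sigma$ can be met, and by the previous paragraph each intersection point contributes a positive number. Some transverse face has a recession cone of dimension $n-2$ that contains $\re\zeta(x_0)$. For suitable $v$ and all small $\epsilon$, this face is met. The intersection number is therefore nonzero.

Now take the map $R^{-a}\re z$ and $\epsilon=R^{-a}\log R$. For each large $R$ we get a point $x(R)\in B$ and a transverse face $\sigma$ with
\begin{equation}\label{face}
\re z(x(R))\in(\log R)\,\sigma.
\end{equation}
Necessarily $x(R)\to x_0$. By definable choice we may assume that $x(R)$ is definable and that $\sigma$ does not depend on $R$.

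\smallskip
\noindent\emph{Step 4: passing to the limit.}
The germs at $R=\infty$ of definable complex valued functions form an algebraically closed valued field $\mathbb K$. Its valuation ring consists of the bounded germs, and its residue map is the limit. Evaluation along $x(R)$ embeds $K_1$ in $\mathbb K$, compatibly with the pole order. Put $\rho=e^{\re z(x(R))}\in T(\mathbb K)$, and let $W_\infty\subset T(\C)$ be the set of limits of $\mathbb K$-points of $\rho^{-1}W$.

We use the basic facts on initial degenerations \cite[\S3.2 and Lemma~3.3.6]{MS}. They hold for value groups of any rank, by the model completeness of algebraically closed valued fields \cite{Rob}. The set $W_\infty$ is algebraic and of pure codimension two. It is defined by the initial forms of $f(\rho w)$, where $f\in K_1[w^{\pm1}]$ vanishes on $W$. Its tropicalization is the star of $\Theta$ at the point determined by $\rho$.

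By \eqref{face}, $W_\infty$ therefore degenerates further to a union of cosets of the subtorus parallel to $\sigma$. These are transversal to the plane $L=d\zeta(T_{x_0}X_0)$. Isolated intersections persist under deformation, so $W_\infty$ has a smooth point transversal to $L$. By Lemma~\ref{linear} there is such a point with $\log|w|\in\re L$. Replacing $x(R)$ by $x(R)+R^{-a}u_0$, $u_0\in\C^2$, translates $W_\infty$ by $e^{-\re d\zeta(u_0)}$. So we may assume that this point is some $c\in(S^1)^n$.

Let $M_*=\{m\in\Z^n:m\cdot\log\rho=O(\log R)\}$, and let $T_*$ be the subtorus where $w^m=1$ for all $m\in M_*$. The coefficients of each $f$ are comparable to powers of $R$. Hence two exponents in the same initial form differ by an element of $M_*$, and $W_\infty$ is invariant under $T_*$.

If $0\neq m\in M_*$, then $|m\cdot z(x(R))|\asymp R^b$ for some $b\geq1$, so the same is true of $y(R)=m\cdot\im z(x(R))$. Since $y$ is definable, $y'$ is eventually monotone and $|y'|\asymp R^{b-1}$. Integration by parts shows that $e^{iy(R)}$ has mean value zero. By Weyl's criterion, $e^{i\im z(x(R))}$ is equidistributed in $(S^1)^n$ modulo $T_*$. So along some sequence $R\to\infty$ it converges to a point $c'\in cT_*$. This is again a smooth point of $W_\infty$ transversal to $L$.

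Along this sequence, consider the analytic set $V_R$ of points $(u,w)$ near $(0,c')$ such that $\rho w$ lies in the fibre of $W$ over $x(R)+R^{-a}u$. It is cut out of $V$ by the equations $w^\sharp=e^{z^\sharp}$, so all its components have dimension at least $n$. It contains points converging to $(0,c')$, and all its limit points lie in $\C^2\times W_\infty$. The maps
\[
G_R(u,w)=w-\rho^{-1}\exp z\big(x(R)+R^{-a}u\big)
\]
converge to $w-c'e^{d\zeta(u)}$, which has an isolated zero on $\C^2\times W_\infty$ at $(0,c')$. Hence, in a small ball around $(0,c')$ and for large $R$, the map $G_R\colon V_R\to\C^n$ is proper over a fixed ball around $0$, and it takes some value in that ball. It is then finite over that ball, and so surjective onto it. A zero of $G_R$ on $V_R$ is the desired point. \qed

\subsection{The case $\kappa(M_0)=1$}
Let $M\subset M_0$ be minimal with $\kappa(M)=1$. Choose coordinates $w=(w',w'')$ and $z=(z',z'')$ in which $M$ corresponds to the first group. On $V$ there is an irreducible relation $P\in K[w'^{\pm1}]$. We normalize it to have constant term $1$, and then its exponents span $M$.

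Over the generic point of $\{P=0\}$, the fibre of $V$ is a hypersurface defined by
\[
Q=\sum_{j=1}^\nu q_j\,w''^{m_j},\qquad m_1=0,
\]
where the $q_j\in K[w'^{\pm1}]$ are prime to $P$. The $m_j$ span $\Q^n/M$, because $\kappa\leq1$ on proper subspaces. There is $g_0\in K[w'^{\pm1}]$, prime to $P$, such that each solution of
\begin{equation}\label{system}
P=Q=0,\qquad g_0\neq0
\end{equation}
lies on $V$. We assume that \eqref{system} has no solution with $w=e^{z(x)}$, and derive a contradiction.

\smallskip
\noindent\emph{Step 1: the Wronskian.}
For any coordinate derivations $D_1,D_2$ of $K$, let
\[
\partial=(D_2P)D_1-(D_1P)D_2.
\]
A change of coordinates only multiplies $\partial$ by an element of $K^*$. Since $\partial P=0$, it acts on the function field $F$ of $\{P=0\}\subset X\times T$. We claim that $\partial(m\cdot z)\neq0$ in $F$ for all $m\neq0$.

Suppose that $\partial t=0$ in $F$, where $t=m\cdot z$, and put $\delta=(D_1t)D_2-(D_2t)D_1$. Then $P$ divides $\delta P=\partial t$. The exponents of $\delta P$ are among the nonzero exponents of $P$, so $\delta P=0$. Each term of $P$ is thus constant along the fibres of $t$. It follows that $z'$ and the coefficients of $P$ lie in the algebraic closure $K_0$ of $\C(t)$ in $K$. Let $Y$ be a curve with function field $K_0$. The general fibre $X_y$ of $X\to Y$ is an irreducible curve.

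The subspace $M'=\{m:m\cdot z\in K_0\}$ contains $M$, and it is proper. Write $Q=\sum Q_iw^{n_i}$, where the $Q_i$ involve only monomials from $M'$ and the $n_i$ are distinct modulo $M'$. There are at least two terms, and no $Q_i$ is divisible by $P$. Apply Proposition~\ref{dense} to $Y$, $P$ and the variables of $M'$. It gives a zero $y$ of $P$ so general that $g_0$ and the $Q_i$ become nonzero rational functions on $X_y$, and the differences $(n_i-n_j)\cdot z$, $i\neq j$, are nonconstant on $X_y$. By Corollary~\ref{zeros}, $Q$ has infinitely many zeros on $X_y$. All but finitely many solve \eqref{system}. This contradiction proves the claim.

The field $F$ has transcendence degree $n+1$ over $\C$. By the claim and Ax's theorem, its field of constants is $\C$. The terms of $Q$ are linearly independent over $\C$ in $F$, so their Wronskian is nonzero. In other words, if
\[
\partial^kQ=\sum_jq_{jk}\,w''^{m_j},\qquad q_{jk}\in K[w'^{\pm1}],
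\]
then $g_1=\det(q_{jk})_{1\leq j\leq\nu,\,0\leq k<\nu}$ is prime to $P$.

\smallskip
\noindent\emph{Step 2: a product of limit currents vanishes.}
Consider any prime divisor along which $z'$ and $z''$ have pole orders $a_1$ and $a_2$ with $0<a_1<a_2$. Put $R_j=R^{a_j}$, and in a chart at this divisor let
\[
\zeta'=\lim z'/R_1,\qquad \zeta''=\lim z''/R_2.
\]
Let $h_1$ be the maximum of $\re m\cdot\zeta'$ over the exponents of $P$, and let $h_2=\max_j\re m_j\cdot\zeta''$. We claim that
\begin{equation}\label{vanish}
dd^ch_1\wedge dd^ch_2=0.
\end{equation}
This measure puts no mass on complex curves, so we may work in a chart $\Delta$ that avoids finitely many exceptional lines. Choose the coordinates so that no $D_i(m\cdot z)$, $m\neq0$, vanishes. Let $Z_R$ be the divisor of $P$ in $\Delta$. By Lemma~\ref{limit},
\begin{equation}\label{conv}
[Z_R]/R_1\to dd^ch_1.
\end{equation}
Put $g=g_0g_1$ and $u_R=R_2^{-1}\log|Q|$. Then $u_R\leq h_2+o(1)$. Notice also that each fixed element of $K[w'^{\pm1}]$ is bounded by $e^{O(R_1)}$.

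Fix $\epsilon>0$, and let $x\in Z_R$ satisfy $|g(x)|\geq e^{-\epsilon R_2}$. By Cramer's rule,
\[
\max_{k<\nu}|\partial^kQ(x)|\geq e^{(h_2(x)-\epsilon-o(1))R_2}.
\]
The flow $\Phi_\lambda$ of the vector field $\partial$ preserves $Z_R$. For $C$ large it is defined for $|\lambda|\leq e^{-CR_1}$ and moves $x$ by $o(1)$. So Lemma~\ref{rouche} applies to
\[
\varphi(\lambda)=e^{-(h_2(x)+\epsilon)R_2}\,Q\big(\Phi_{\lambda e^{-CR_1}}(x)\big),
\]
with $\eta=e^{-3\epsilon R_2}$ and $\rho=c\eta$. If $|\varphi(0)|<\eta(c\rho)^\nu$, then $\varphi$ has a zero with $|\lambda|<\rho$. At the corresponding point, $g$ differs from $g(x)$ by at most $\rho e^{O(R_1)}$, so it is nonzero. This would solve \eqref{system}. Therefore, for large $R$,
\[
u_R>h_2-C_1\epsilon\quad\text{on }Z_R\cap\{|g|\geq e^{-\epsilon R_2}\},\qquad C_1=3(\nu+1).
\]

The plurisubharmonic function $\tilde u_R=\max(u_R,h_2-C_1\epsilon)$ is thus pluriharmonic near this part of $Z_R$, and $|\tilde u_R-h_2|\leq C_1\epsilon$ everywhere. Let
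\[
\psi_R=\max(R_2^{-1}\log|g|,-\epsilon)-\delta_R,
\]
where $\delta_R\to0$ is chosen so that $\psi_R\leq0$. Then $\psi_R$ is plurisubharmonic, and $|\psi_R|\geq\epsilon$ on the support of $[Z_R]\wedge dd^c\tilde u_R$. Let $\chi\geq0$ be a test function. The Chern--Levine--Nirenberg inequality \cite[Ch.~III, \S3]{Dem} gives
\[
\int\chi\,[Z_R]\wedge dd^c\tilde u_R
\leq\frac1\epsilon\int\chi|\psi_R|\,[Z_R]\wedge dd^c\tilde u_R
\leq\frac{C_\chi}\epsilon\int_{\Delta'}|\psi_R|\,[Z_R]\wedge dd^c|x|^2,
\]
where $\Delta'\Subset\Delta$ is a neighbourhood of the support of $\chi$.

For each $\epsilon'>0$, the mass of $[Z_R]$ on $\{|g|\leq e^{-\epsilon'R_2}\}$ is $o(R_1)$. This is Lemma~\ref{gcd} for the variables $w'$, with $\gamma_R=\epsilon'R_2/R_1$. Hence the right-hand side above is $o(R_1)$. By Stokes' theorem,
\[
\int\chi\,[Z_R]\wedge dd^ch_2\leq o(R_1)+\int(h_2-\tilde u_R)\,[Z_R]\wedge dd^c\chi\leq o(R_1)+O(\epsilon R_1).
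\]
Since $h_2$ is continuous, \eqref{vanish} follows from \eqref{conv} on letting $R\to\infty$ and then $\epsilon\to0$.

\smallskip
\noindent\emph{Step 3: a divisor where the product is positive.}
Blow up further so that $(1:z')$ is a morphism and $H$ has simple normal crossing support. Let $H'$ be the polar divisor of $z'$. Then $0\neq H'\leq H$, and $H'\neq H$ since $M\subset M_0$. The support of $H$ is connected, because $H$ is nef and big.

Assume first that $H'$ is not proportional to $H$. Then there are two intersecting components of $H$ with different ratios between their multiplicities in $H'$ and in $H$. Let $y_1,y_2$ be local equations for them at a common point. Near this point
\[
z'=y^{-\alpha}(v'+o(1)),\qquad z''=y^{-\beta}(v''+o(1)),
\]
where $v',v''\neq0$, and $\alpha,\beta\in\Z_{\geq0}^2$ are linearly independent with $\alpha\leq\beta$. Blow up the point. On the exceptional curve $0<a_1<a_2$, and
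\[
\zeta'=v'y^{-\alpha},\qquad\zeta''=v''y^{-\beta}.
\]
The exponents of $P$ and $Q$ span $M$ and $\Q^n/M$. So $h_1$ and $h_2$ are non-harmonic functions of $y^{-\alpha}$ and of $y^{-\beta}$, respectively. These two monomials define a covering of $(\C^*)^2$. Hence $dd^ch_1\wedge dd^ch_2$ is the pullback of a product of two nonzero measures, contrary to \eqref{vanish}.

Assume now that $H'=pH_0$ and $H=qH_0$ for a divisor $H_0$ and integers $0<p<q$. We use the divisor $E$. The maps $\zeta'$ and $\zeta''$ are defined on the total space of $\mathcal O(-H_0)|_E$ and are homogeneous of degrees $p$ and $q$. They vanish only on the zero section. Since $H\cdot E>0$, the map $\zeta''$ is an immersion off the zero section and finitely many fibres. The current $\mathcal T=dd^ch_1$ is nonzero, and by homogeneity its support accumulates at the zero section.

After adding a pluriharmonic function to $h_2$ we have $h_2\geq2c|\re\zeta''|$ for some $c>0$. Put
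\[
\phi=c\big(\re(\zeta''\cdot\zeta'')+\tfrac12|\zeta''|^2\big)+\eta\log|\zeta''|+\tfrac c4.
\]
Where $|\zeta''|=1$ we have $\phi=2c|\re\zeta''|^2-c/4<h_2$. So $U=\{\phi>h_2,\ |\zeta''|<1\}$ is relatively compact in $\{0<|\zeta''|<1\}$. For small $\eta>0$ it meets the support of $\mathcal T$. The comparison principle of Bedford and Taylor gives
\[
0<\frac c2\int_U\mathcal T\wedge dd^c|\zeta''|^2\leq\int_U\mathcal T\wedge dd^c\phi\leq\int_U\mathcal T\wedge dd^ch_2.
\]
This again contradicts \eqref{vanish}, and Proposition~\ref{surface} is proved. \qed

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
The case $\kappa=0$ is trivial. If $\kappa=1$, then over an open subset of $X$ the variety $V$ is given by one Laurent polynomial with at least two terms. We apply Corollary~\ref{zeros} on general curves in $X$. Let $\kappa=2$, so that $\dim X\geq2$.

If $\dim X\geq3$, intersect $V$ with a very general affine hyperplane in the variables $z$. The section is irreducible by Bertini's theorem, and it has $\kappa=2$. It is free, since a function that is constant on all general sections is constant. To check rotundity, fix a subspace $M$. The transcendence degree in the definition drops only if $\C(X)$ is algebraic over the field in question, and then it drops by one. In that case it was $\dim X+\dim M-\kappa(M)\geq\dim M+1$ to begin with. So the section is rotund. The hyperplane can be chosen so that its intersection with $X$ is not contained in a given proper subvariety. We may therefore assume that $\dim X=2$.

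Choose a minimal subspace $M$ with $\kappa(M)=2$, and coordinates in which it corresponds to variables $(z_*,w_*)$. Let $V_*$ be the closure of the projection of $V$ to the variables $(z,w_*)$. Then $V$ is the product of $V_*$ and a torus. It is thus enough to find points $(x,e^{z_*(x)})\in V_*$ for a Zariski dense set of $x\in X$.

If $z_*$ is generically finite on $X$, this is Proposition~\ref{surface}. Otherwise, the closure of the projection of $V_*$ to the variables $(z_*,w_*)$ is free and rotund, and its additive projection is a curve. By Theorem~\ref{curve} its exponential points are Zariski dense. So they meet the image of every nonempty open subset of $V_*$.
\end{proof}

Theorem~\ref{main} asserts density in $X$ and not in $V$. The following example shows what the stronger statement, or the case $\kappa=3$, would involve.

\begin{example}\label{dioph}
Let $V\subset\C^3\times(\C^*)^3$ be given by
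\[
(2-z_1)w_1=2+z_1,\qquad z_2=z_1^4,\qquad z_3=2\pi iw_2.
\]
It is free and rotund, with $\kappa=\dim X=2$. Writing $z_1=2it$, we see that its exponential points correspond to the roots of $\tan t=t$. Such a point lies on $\{w_3=1\}$ exactly when $e^{16t^4}$ is an integer.

For a nonzero polynomial $p$, add variables $(z_4,w_4)$ and the equation $w_4=p(z_1)(w_3-1)$. This gives a free and rotund variety with $\kappa=3$; cf.\ \cite[Section~3]{AG}. Zilber's conjecture for these varieties says that $e^{16t^4}\notin\Z$ for infinitely many roots $t$ of $\tan t=t$. The counting argument of Section~\ref{sec:curve} does not apply here, because the integers involved grow faster than any power of $t$. \qed
\end{example}

\end{document}
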